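# Residually finite varieties with a weak difference term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a variety of finite signature with a weak difference term which has arbitrarily large finite subdirectly irreducible members also has an infinite one. This settles Pixley's problem for congruence modular varieties, and hence for varieties of quasigroups and loops. It also settles the restricted Quackenbush problem for all finite Taylor algebras. The proof bounds the index of the centralizer of the monolith, shows that this centralizer is abelian, and turns it into a cocyclic module over a finitely generated ring.

## 0. Introduction

In 1971, R. W. Quackenbush [16] asked whether a variety generated by a finite algebra must contain an infinite subdirectly irreducible algebra as soon as it contains arbitrarily large finite ones. For groups the answer is positive even without finite generation, by the work of A. Yu. Ol'shanskii [15]. In general it is negative, as R. McKenzie showed in [14], but his counterexample has infinitely many basic operations. The question for finite signatures is known as the *restricted Quackenbush problem*.

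Positive answers to the restricted problem were obtained for congruence modular varieties in [2] and, more generally, for varieties omitting the tame congruence types 1 and 5 in [5, Chapter 10]. Both results need a finite generating algebra. A. F. Pixley raised the question for arithmetical varieties of finite signature without this assumption (see [6], [9]). K. A. Kearnes and R. Willard [9] solved it for all congruence meet-semidistributive varieties.

The algebras covered by [9] have no non-zero abelian congruences. As far as I know, Pixley's problem has remained open for congruence modular varieties, and even for congruence permutable ones; I recall the latter case as one of the problems of [18]. Likewise, I know of no solution of the restricted Quackenbush problem for Taylor algebras, that is, for varieties omitting only type 1. The aim of this paper is to solve both problems. They are special cases of Theorem 8.1, which concerns all varieties with a weak difference term and also contains the theorem of [9].

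The use of cocyclic modules has a precedent in the paper [4] of D. Herbera, T. Kepka and P. Němec on hamiltonian distributive quasigroups. There, a question about quasigroups is passed to subdirectly irreducible objects and then to cocyclic modules, which are studied inside the injective hull of their socle. Section 7 takes a similar step for arbitrary algebras. Most of the work goes into showing that the ring of the resulting modules can be chosen finitely generated and the same for infinitely many algebras.

Several ideas are borrowed. Splitting and shortening chains of translations goes back to K. A. Baker [1] and Willard [17], and Section 5 follows the general plan of [9]. Lemma 3.1 is the pumping argument for trees, carried out in an ultraproduct. Section 6 combines the minimal sets of [5] with a construction of large subdirectly irreducible algebras from [2]. The module attached to an abelian congruence comes from [3, Chapter 9]. Proposition 7.2 is essentially the case of modules, which to my recollection is due to K. R. Goodearl. The main new step is 4.2, which makes the shortening method work for an abelian monolith.

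The text consists of Sections 1–8. Section 1 fixes the terminology, and Section 2 shows that neither hypothesis of the theorem can be omitted. Sections 3 and 4 provide witnesses of bounded depth for failures of the term condition. They are used in Section 5 to bound the index of the centralizer of the monolith. Section 6 proves that this centralizer is abelian, and Section 7 treats cocyclic modules. The parts are put together in Section 8.

## 1. Preliminaries

**1.1 (Varieties)** An algebra is *subdirectly irreducible* if it has a smallest non-zero congruence, its *monolith*. A variety $\mathcal V$ is *residually finite* if all its subdirectly irreducible members are finite. Equivalently, any two distinct elements of any $A\in\mathcal V$ are separated by a congruence of finite index. The variety has a *finite residual bound* if the orders of its subdirectly irreducible members are bounded by an integer. All signatures are finite unless stated otherwise. Ultraproducts are taken over non-principal ultrafilters.

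**1.2 (Polynomials)** A *polynomial* of $A$ is given by a term whose leaves are variables or elements of $A$. Its *depth* is the height of this term. A *translation of length* $\ell\ge0$ is a composite of $\ell$ maps of the form $z\mapsto f(a_1,\dots,z,\dots,a_n)$, with $f$ a basic operation.

A pair $e=(a,b)$ is *proper* if $a\ne b$. For a unary polynomial $f$ and a binary polynomial $t$, we put
$$f(e)=(f(a),f(b)),\qquad t(z,e)=(t(z,a),t(z,b)).$$

Let $\rho\ge2$ bound the arities of the basic operations. For pairs $p=(x,y)$ and $e$, write $p\to_k e$ if the components of $e$ are joined by a chain of at most $\rho^k$ links $\{F(x),F(y)\}$, each $F$ being a translation of length at most $k$. The following facts are immediate.

- The relation $\to_k$ is defined by a first order formula.
- $e\in\operatorname{Cg}(p)$ if and only if $p\to_k e$ for some $k$.
- If $p\to_k q$ and $q\to_\ell e$, then $p\to_{k+\ell}e$.
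- If $f$ has depth at most $k$, then $p\to_k f(p)$. (Change the occurrences of the variable one at a time.)

**1.3 (Centralizers)** Let $\alpha$ be a congruence of $A$. Its *centralizer* $(0:\alpha)$ consists of the pairs $(x,y)$ such that
$$t(x,\bar u)=t(x,\bar v)\iff t(y,\bar u)=t(y,\bar v)$$
for all polynomials $t$ and all coordinatewise $\alpha$-related tuples $\bar u,\bar v$. It is a congruence. The displayed equivalence remains true when $x,y$ are tuples related by $(0:\alpha)$.

The congruence $\alpha$ is *abelian* if $\alpha\subseteq(0:\alpha)$. A monolith $\mu$ is either abelian or satisfies $(0:\mu)=0$.

**1.4 (Weak difference terms)** Call $(u,v)$ a *Mal'cev pair* for a ternary operation $d$ if
$$d(u,v,v)=d(v,v,u)=u,\qquad d(v,u,u)=d(u,u,v)=v.$$
A term $d$ is a *weak difference term* of $\mathcal V$ if every pair in an abelian congruence of a member of $\mathcal V$ is a Mal'cev pair for $d$. In particular, $d$ is idempotent.

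Such a term exists in every congruence modular variety [3] and in every congruence meet-semidistributive variety (see [7]). It also exists in every locally finite *Taylor variety*, that is, a locally finite variety satisfying a non-trivial idempotent Mal'cev condition [5, Theorems 7.12 and 9.6].

We use two standard facts.

(A1) *A reflexive relation which is compatible with $d$ and consists of Mal'cev pairs is an equivalence.* For symmetry, apply $d$ to $(v,v),(u,v),(u,u)$. For transitivity, apply it to $(u,v),(v,v),(v,w)$. Consequently, if $e$ lies in an abelian congruence, then $\operatorname{Cg}(e)$ is the set of all $f(e)$, with $f$ a unary polynomial.

(A2) *Every class of an abelian congruence $\alpha$ is an abelian group in which $d(x,y,z)=x-y+z$, and any element of the class may serve as zero. Polynomials induce affine maps from products of classes to classes.* Indeed, let $\bar x,\bar y,\bar z$ be $\alpha$-related and let $f$ be a polynomial. The expression $d\big(f(\bar w),f(\bar y),f(d(\bar x,\bar w,\bar u))\big)$ takes the same value at $\bar w=\bar x$ and $\bar w=\bar y$ when $\bar u=\bar y$. Hence it does so when $\bar u=\bar z$. Thus $d$ commutes with every polynomial, including itself, on the classes, and (A2) follows (see [3, Chapter 5]).

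**1.5 (Rings and modules)** Rings are associative with unit, and modules are unitary left modules. A module is *cocyclic* if it has a smallest non-zero submodule, its socle. It then embeds in the injective hull of its socle. A module is *residually finite* if its submodules of finite index intersect in zero. This property is inherited by submodules.

## 2. Two examples

Both examples are folklore.

**2.1** Consider the variety of sets with two mutually inverse unary operations. Elements of different orbits are separated by a congruence with two classes. Distinct elements of one orbit are separated by mapping that orbit onto a finite cycle and all other orbits to a point. So the variety is residually finite. Cycles of prime length are simple, so there is no finite residual bound. Thus finiteness of the signature is not sufficient.

**2.2** Let $R$ be the ring of those sequences in $\prod_n\mathbb F_{2^n}$ which are eventually $0$ or eventually $1$. It is commutative and von Neumann regular, so its cocyclic modules are simple. The simple modules are finite and have unbounded orders. The variety of $R$-modules is therefore congruence permutable and residually finite, with no finite residual bound. Its signature is infinite.

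## 3. Polynomials of bounded depth

From now until the end of Section 7, $\mathcal V$ is a residually finite variety of finite signature with a weak difference term $d$. We may, and do, count $d$ among the basic operations.

**3.1 Lemma.** *Let $r,r'$ be terms in four variables. There is an integer $k$ with the following property. Let $A\in\mathcal V$ and $x,y,a,b\in A$, and put*
$$W(t)=\big(t(x,a),t(x,b),t(y,a),t(y,b)\big)$$
*for every binary polynomial $t$. If $r(W(t))\ne r'(W(t))$ for some $t$, then this holds for some $t$ of depth at most $k$.*

*Proof.* Suppose not. For every $n$, choose an algebra $A_n$ and four elements for which the inequality has a witness, but none of depth at most $n$. Let $t_n$ be a witness with the fewest nodes. Let $t_n=t_{n,0},t_{n,1},\dots,t_{n,n}$ be the first subterms along a longest branch.

Let $U$ be an ultraproduct of the $A_n$, and let $W_i\in U^4$ be represented by the quadruples $W(t_{n,i})$, $n\ge i$. Fix $i$. Since the signature is finite, the top symbol of $t_{n,i}$ and the position of $t_{n,i+1}$ below it are the same for almost all $n$. Hence $W_i=\Phi_i(W_{i+1})$ for a translation $\Phi_i$ of $U^4$, whose parameters are represented by the quadruples of the other immediate subterms.

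We have $r(W_0)\neq r'(W_0)$. Let $\theta$ be a congruence of $U$ of finite index separating these two elements. There are $i<j$ with $W_i\equiv W_j$ modulo $\theta$ in all four coordinates. Then $W'=\Phi_0\cdots\Phi_{i-1}(W_j)$ is congruent to $W_0$, and so $r(W')\ne r'(W')$.

Now $W'$ is represented by the quadruples $W(t_n')$, where $t'_n$ arises from $t_n$ by replacing $t_{n,i}$ with its proper subterm $t_{n,j}$. For almost all $n$, the term $t_n'$ is thus a smaller witness, a contradiction. ∎

**3.2 Lemma.** *Let $a,b\in A\in\mathcal V$. Then $\operatorname{Cg}(a,b)$ is abelian if and only if, for every binary polynomial $t$,*
$$d\big(t(a,b),t(a,a),t(b,a)\big)=t(b,b)\quad\text{and}\quad d\big(t(b,a),t(b,b),t(a,b)\big)=t(a,a).$$

*Proof.* The equalities are necessary by (A2). Conversely, assume that they hold, and put $\alpha=\operatorname{Cg}(a,b)$.

Taking $t$ dependent on one variable only, we see that $(f(a),f(b))$ is a Mal'cev pair for every unary polynomial $f$. By (A1), these pairs make up $\alpha$. To prove $(a,b)\in(0:\alpha)$, it therefore suffices to show that
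$$t(a,a)=t(a,b)\iff t(b,a)=t(b,b)$$
for binary $t$. All four values lie in one $\alpha$-class, on which $d$ is a Mal'cev operation. So the two implications follow from the two equalities. Since $(0:\alpha)$ is a congruence, it contains $\alpha$. ∎

**3.3 Lemma.** *There is an integer $k_1$ with the following property. If $A\in\mathcal V$, $e=(a,b)\in A^2$ and $\operatorname{Cg}(e)$ is not abelian, then there are unary polynomials $f,g$ of depth at most $k_1$ such that*

(i) *$e\to_{k_1}(f(z),g(z))$ for all $z\in A$;*

(ii) *exactly one of the equalities $f(a)=g(a)$, $f(b)=g(b)$ holds.*

*Proof.* Let $\Sigma_k$ denote the conclusion with $k$ in place of $k_1$. It is a first order property of $(A,a,b)$, and $\Sigma_k$ implies $\Sigma_{k+1}$.

If $\alpha=\operatorname{Cg}(e)$ is not abelian, then $e\notin(0:\alpha)$. Take $t,\bar u,\bar v$ violating the equivalence in 1.3. The polynomials $f(z)=t(z,\bar u)$ and $g(z)=t(z,\bar v)$ show that $\Sigma_k$ holds for some $k$.

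By 3.1 and 3.2, the statement that $\operatorname{Cg}(a,b)$ is not abelian is also a first order property in $\mathcal V$. The compactness theorem now gives a common value of $k$. ∎

## 4. Tests

Let $k_0$ be the integer given by 3.1 for the equality
$$d\big(t(x,b),t(x,a),t(y,a)\big)=d\big(t(x,a),t(x,a),t(y,b)\big),\tag{P}$$
and put $c=\max(k_0+2,\,k_1+1)$.

In this section and the next, $A\in\mathcal V$ is subdirectly irreducible, $\mu$ is its monolith and $\nu=(0:\mu)$. The letter $e$, with or without indices, denotes a proper pair in $\mu$.

**4.1** We define certain maps $T:A\to\mu$, called *tests for $e$*. We also define relations $p\vdash_\ell e$ for $p=(x,y)\in A^2$ and $\ell\geq0$.

(a) Let $\mu$ be non-abelian. A test for $e$ is a map $T(z)=(f(z),g(z))$, where $f,g$ have depth at most $k_1$ and satisfy 3.3(i). The relation $p\vdash_\ell e$ means $p\to_\ell e$.

(b) Let $\mu$ be abelian. A test for $e$ is a map $T(z)=s(z,e)$, where $s$ is a binary polynomial of depth at most $k_0+2$. The relation $p\vdash_\ell e$ means that there are a pair $e_0$ and a binary polynomial $t$ of depth at most $\ell$ such that one of $t(x,e_0)$, $t(y,e_0)$ equals $e$ and the other is not proper.

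In both cases, a proper value of a test for $e$ is said to be obtained from $e$ in one *step*. A test $T$ *splits* a pair $(u,v)$ if exactly one of $T(u),T(v)$ is proper. That value is the *outcome*. If $T$ splits the two ends of a finite sequence, then it splits two consecutive members of it. Clearly, $\vdash_\ell$ implies $\vdash_{\ell+1}$.

**4.2 Proposition.**

(i) *If $p\vdash_\ell e$, then $p\to_{\ell+1}e$.*

(ii) *If $p\vdash_\ell e$ and $e'$ is obtained from $e$ in one step, then $p\vdash_{\ell+c}e'$.*

(iii) *If $F$ is a translation of length at most $\ell$ and a test for $e$ splits $F(p)$ with outcome $e'$, then $p\vdash_{\ell+c}e'$.*

(iv) *If $p\vdash_\ell e$, then some test for $e$ splits $F(p)$ for some translation $F$ of length at most $\ell$.*

(v) *If $p\notin\nu$, then $p\vdash_\ell e$ for some $\ell$.*

*Proof.* Let $p=(x,y)$ and $e=(a,b)$.

First, let $\mu$ be non-abelian. Then (i), (ii) and (v) follow from 1.2. For (iii), write $F(p)=(u,v)$, with $f(u)=g(u)$ and $e'=(f(v),g(v))$, say. The sequence $f(v)$, $f(u)=g(u)$, $g(v)$ shows that $F(p)\to_{k_1+1}e'$. For (iv), Lemma 3.3 gives a test for $e$ which splits $(a,b)$. This test splits a link of the chain witnessing $p\to_\ell e$.

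Now let $\mu$ be abelian. By (A1), every pair in $\mu$ is a polynomial image of every proper pair in $\mu$.

For (i), let $e_0=(a_0,b_0)$ and $t(y,e_0)=e$, say. Use the sequence $t(y,a_0)$, $t(x,a_0)=t(x,b_0)$, $t(y,b_0)$.

For (ii), let $e'=s(z_0,e)$ and use the polynomial $s(z_0,t(z,w))$. For (iii), use $s(F(z),w)$, with $e_0=e$.

For (v), take $t,\bar u,\bar v$ violating the equivalence in 1.3. The pairs $(u_i,v_i)$ are polynomial images of $e$. So there is a binary polynomial $t'$ such that exactly one of $t'(x,e)$, $t'(y,e)$ is proper. Compose $t'$ with a polynomial mapping that pair to $e$.

It remains to prove (iv). By symmetry, assume that $t(x,e_0)=(u,u)$ and $t(y,e_0)=(a,b)$, where $t$ has depth at most $\ell$. There are two cases.

Suppose that $d(u,u,a)=d(u,u,b)$. The test
$$T(z)=\big(d(z,z,a),\,d(z,z,b)\big)$$
splits $(u,a)$, because $T(a)=(a,b)$. As $(u,a)=(t(x,a_0),t(y,a_0))$, we have $p\to_\ell(u,a)$. Hence $T$ splits a link of the corresponding chain.

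Suppose that $d(u,u,a)\ne d(u,u,b)$. Write $e_0=f(e)$ for a unary polynomial $f$. The polynomial $t(z,f(w))$ violates (P). By the choice of $k_0$, some polynomial $t_1$ of depth at most $k_0$ violates (P). Put $v=t_1(x,a)$, $v'=t_1(x,b)$ and
$$s(z,w)=d\big(d(v',t_1(x,w),v),\;v,\;t_1(z,w)\big).$$
Since $(v,v')\in\mu$ is a Mal'cev pair, we have
$$s(z,a)=d(v',v,t_1(z,a)),\qquad s(z,b)=d(v,v,t_1(z,b)).$$
For $z=x$, both values equal $v'$. For $z=y$, they are the two sides of (P) for $t_1$, so they differ. The depth of $s$ is at most $k_0+2$. Thus the test $s(z,e)$ splits $p$ itself. ∎

## 5. The index of the centralizer

Call $e$ *$(n,\ell)$-heavy* if there are $P_1,\dots,P_n\in A^2$, with $P_i=(P_i^1,P_i^2)$, such that for all $i<j$ we have
$$(P_i^\sigma,P_j^\sigma)\vdash_\ell e\quad\text{for some }\sigma\in\{1,2\}.$$
For $n\ge2$, put
$$N=\binom n2,\qquad h=(N+1)c,\qquad L=Nh+1,\qquad H=H(n)=nL+2h.$$
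These numbers do not depend on $A$.

**5.1 Lemma.** *Let $p\vdash_\ell e$ with $\ell>H$. In at most $N+1$ steps, one can obtain from $e$ a pair $e'$ such that either $p\vdash_{\ell-L+h}e'$ or $e'$ is $(n,H)$-heavy.*

*Proof.* By 4.2(iv), a test for $e$ splits $q=F(p)$, where $F$ has length $\lambda\le\ell$. Let $e_0$ be the outcome. By 4.2(iii), we have $q\vdash_c e_0$ and $p\vdash_{\lambda+c}e_0$. If $\lambda\le\ell-L$, take $e'=e_0$.

Otherwise $\lambda>(n-1)L$. For $1\le i\le n$, factor $F=G_iF_i$, where $G_i$ has length $(i-1)L$ and $F_i$ has length $\lambda-(i-1)L$. Put $P_i=F_i(p)$, so that $G_i(P_i)=q$.

Enumerate the $N$ pairs of indices $i<j$. We construct $e_1,\dots,e_N$, each obtained from its predecessor in one step. By 4.2(ii), we shall have $q\vdash_{(r+1)c}e_r$.

Let $e_{r-1}$ be given, and let $(i,j)$ be the $r$-th pair of indices. By 4.2(iv), a test $T$ for $e_{r-1}$ splits $E(q)$, where $E$ is a translation of length at most $Nc$. Put $\Phi=EG_i$. Then $T$ splits the ends of the sequence
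$$\Phi(P_i^1),\quad\Phi(P_j^1),\quad\Phi(P_j^2),\quad\Phi(P_i^2).$$
Hence it splits two consecutive members. Let $e_r$ be the outcome.

If these are the two middle members, they form the pair $EG_iF_j(p)$. The translation $EG_iF_j$ has length at most $\ell-L+Nc$. By 4.2(iii), $p\vdash_{\ell-L+h}e_r$, and we stop with $e'=e_r$.

If not, they form the image of some $(P_i^\sigma,P_j^\sigma)$ under $\Phi$. Then 4.2(iii) gives $(P_i^\sigma,P_j^\sigma)\vdash_{nL+h}e_r$.

If we never stop, then 4.2(ii) shows that $e_N$ is $(n,H)$-heavy, with witnesses $P_1,\dots,P_n$. ∎

**5.2 Lemma.** *From an $(n,\ell)$-heavy pair one can obtain an $(n,H(n))$-heavy pair in at most $N(N+1)\ell$ steps.*

*Proof.* Let $p_1,\dots,p_N$ be the pairs $(P_i^\sigma,P_j^\sigma)$ occurring in the definition of heaviness. We keep a current pair $e$ and integers $\ell_r\ge0$ with $p_r\vdash_{\ell_r}e$. Initially $\ell_r=\ell$ for all $r$.

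If all $\ell_r\le H$, we are done. If some $\ell_r>H$, apply 5.1 to $p_r$. If its second alternative occurs, we are done again. Otherwise pass to $e'$. Then $\ell_r$ may be replaced with $\ell_r-L+h$, and, by 4.2(ii), every other $\ell_s$ with $\ell_s+h$. The sum of the $N$ integers drops by $L-Nh=1$. Hence 5.1 is applied at most $N\ell$ times. ∎

**5.3 Theorem.** *There is an integer $m$ such that $|A/(0:\mu)|\le m$ for every subdirectly irreducible $A\in\mathcal V$ with monolith $\mu$.*

*Proof.* Suppose that $|A/\nu|\ge n\ge2$. Choose $x_1,\dots,x_n$ in distinct $\nu$-classes and put $P_i=(x_i,x_i)$. By 4.2(v), any $e$ is $(n,\ell)$-heavy for some $\ell$. By 5.2, there is an $(n,H(n))$-heavy pair $e_n$.

For $j\ge3$, a $(j,H(j))$-heavy pair $e_j$ is also $(j-1,H(j))$-heavy. By 5.2, it yields a $(j-1,H(j-1))$-heavy pair $e_{j-1}$ in at most $D(j)$ steps, where $D(j)$ depends only on $j$ and $c$. Descend in this way from $e_n$ to $e_2$. By 4.2(ii), the pair $e_2$ is $(j,\ell_j)$-heavy for every $2\le j\le n$, where
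$$\ell_j=H(j)+c\sum_{i=3}^{j}D(i).$$
The point is that $\ell_j$ depends neither on $A$ nor on $n$.

If the theorem fails, such an algebra with such a pair exists for every $n$. Take an ultraproduct $U$ of these algebras, and let $(a,b)$ be the resulting proper pair. We use 4.2(i) and the first order definability of $\to_{\ell_j+1}$. They show that for every $j$ there are $P_1,\dots,P_j\in U^2$ such that, whenever $i<i'$,
$$(a,b)\in\operatorname{Cg}(P_i^\sigma,P_{i'}^\sigma)\quad\text{for some }\sigma.$$

Let $\theta$ be a congruence of finite index $k$ separating $a$ and $b$. For $j>k^2$, two of the $P_i$ are congruent modulo $\theta$ in both coordinates. Hence $(a,b)\in\theta$, a contradiction. ∎

## 6. The centralizer of an abelian monolith

In this section, $A\in\mathcal V$ is subdirectly irreducible, and hence finite. Its monolith $\mu$ is abelian, $\nu=(0:\mu)$, and $(a,b)\in\mu$ is a fixed proper pair.

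Among the unary polynomials fixing $a$ and $b$, choose one, $\varepsilon$, with image of least size. Replacing it by a power, we may assume that it is idempotent. Put $C=\varepsilon(A)\cap a/\nu$.

**6.1 Lemma.**

(i) *Some ternary polynomial $M$ with values in $\varepsilon(A)$ induces a Mal'cev operation on $C$.*

(ii) *For every proper pair $(u,v)\in\nu$ there is a unary polynomial $g$ with values in $\varepsilon(A)$ such that $g(u)=a$ and $g(v)=b$.*

*Proof.* (i) Let $f$ be a unary polynomial with values in $\varepsilon(A)$ and $f(a)\ne f(b)$. By (A1), some polynomial $f'$ maps $(f(a),f(b))$ to $(a,b)$. Then $f'f\varepsilon$ fixes $a$ and $b$. By the minimality of $\varepsilon(A)$, the map $f$ permutes $\varepsilon(A)$.

Put $D=\varepsilon d$. This operation preserves $C$ and is idempotent on it. For $y\in C$, put
$$\lambda_y(z)=D(z,y,y),\qquad \kappa_y(z)=D(y,y,z).$$
Both $\lambda_a$ and $\kappa_a$ fix $a$ and $b$. Since $(a,y)\in(0:\mu)$, neither $\lambda_y$ nor $\kappa_y$ identifies $a$ with $b$. So both maps permute $\varepsilon(A)$, and both fix $y$. With $k=|A|!-1$, the polynomial
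$$M(x,y,z)=D\big(\lambda_y^k(x),\,y,\,\kappa_y^k(z)\big)$$
satisfies $M(x,y,y)=x$ and $M(y,y,z)=z$ on $C$.

(ii) Consider the pairs in $C^2$ of the form $(g(u),g(v))$, where $g$ is a polynomial with values in $\varepsilon(A)$. They form a reflexive relation on $C$ compatible with $M$. By (A1), it is an equivalence.

Since $(a,b)\in\operatorname{Cg}(u,v)$, there is a chain of translation images of $(u,v)$ from $a$ to $b$. It lies in $a/\nu$. Applying $\varepsilon$ to it, we see that $(a,b)$ belongs to our equivalence. ∎

**6.2 Proposition.** *The congruence $\nu$ is abelian.*

*Proof.* Suppose not. Then there are $(x,y)\in\nu$, $\nu$-related tuples $\bar u,\bar v$ and a polynomial $t$ with
$$t(x,\bar u)=t(x,\bar v),\qquad t(y,\bar u)\ne t(y,\bar v).$$
By 6.1(ii), we may assume that $t(y,\bar u)=a$, $t(y,\bar v)=b$ and $t(x,\bar u)\in C$. The polynomial $s(z,\bar w)=M\big(t(z,\bar w),t(z,\bar u),a\big)$ then satisfies
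$$s(x,\bar u)=s(x,\bar v)=s(y,\bar u)=a,\qquad s(y,\bar v)=b.\tag{1}$$

Let $B\le A^\omega$ consist of the sequences whose entries all lie in one $\nu$-class. For $(w,w')\in\nu$, let $[w,w']_i\in B$ have $w'$ at place $i$ and $w$ elsewhere. Put $\mathbf b_i=[a,b]_i$, and let $\mathbf a$ be the constant sequence with value $a$. Let $\gamma$ be the congruence of $B$ generated by all pairs $(\mathbf b_i,\mathbf b_j)$.

We claim that $(\mathbf a,\mathbf b_0)\notin\gamma$. Regard $G=a/\mu$ as an abelian group with zero $a$. Let $S$ be the set of sequences over $G$ having finite support and sum zero. Then $\mathbf a\in S$ and $\mathbf b_0\notin S$. So it suffices to show that $F(\mathbf b_i)\in S$ implies $F(\mathbf b_j)\in S$, for $i\neq j$ and every unary polynomial $F$ of $B$.

At place $k$, the polynomial $F$ acts as $f_k(z)=r(\bar w_k,z)$, where $r$ is a term and the tuples $\bar w_k$ are $\nu$-related. If $F(\mathbf b_i)\in S$, then $f_i(a),f_i(b),f_j(a),f_j(b)\in G$.

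For $\bar w=\bar w_i$, the polynomial $d\big(r(\bar w,z),f_i(z),a\big)$ takes the value $a$ at both $z=a$ and $z=b$. Since $\nu=(0:\mu)$, its two values also agree for $\bar w=\bar w_j$. That is,
$$f_j(a)-f_i(a)=f_j(b)-f_i(b).$$
The sequences $F(\mathbf b_i)$ and $F(\mathbf b_j)$ differ at most at places $i$ and $j$, and this equality says that they have the same sum. The claim follows.

As $B/\gamma\in\mathcal V$, some congruence $\theta\supseteq\gamma$ of finite index separates $\mathbf a$ and $\mathbf b_0$. Choose $i\ne j$ with $[x,y]_i\equiv[x,y]_j$ modulo $\theta$. By (1),
$$\mathbf b_0\equiv\mathbf b_i=s\big([x,y]_i,[\bar u,\bar v]_i\big)\equiv s\big([x,y]_j,[\bar u,\bar v]_i\big)=\mathbf a\pmod\theta,$$
a contradiction. ∎

## 7. Cocyclic modules

**7.1 Lemma.** (cf. [11]) *A proper ideal $I$ of finite index in a finitely generated ring $R$ is finitely generated as a right ideal.*

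*Proof.* Let $X$ be a finite generating set of $R$, and let $Y$ be a transversal of $I$ containing $1$. Let $J$ be the right ideal generated by those elements $yx-y'$ and $y-y'-y''$ which lie in $I$, where $x\in X$ and $y,y',y''\in Y$.

The set $Y+J$ is an additive subgroup containing $1$ and closed under right multiplication by $X$. Hence $Y+J=R$. Since $J\subseteq I$, we get $J=I$. ∎

**7.2 Proposition.** *Let $R$ be a finitely generated ring, and let $M_1,M_2,\dots$ be finite cocyclic $R$-modules of unbounded orders. Then some factor module of $\prod M_n$ is not residually finite.*

*Proof.* Residual finiteness passes to submodules, so it suffices to find a subfactor without this property. Passing to a subsequence, we may assume that $|M_n|\to\infty$, and that the socles $S_n$ are either all isomorphic or pairwise non-isomorphic.

In the first case, embed all the $M_n$ in the injective hull of their common socle. The sum of their images is an infinite cocyclic module, so it is not residually finite. It is a factor of $\bigoplus M_n$.

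In the second case, put $W=\prod S_n/\bigoplus S_n\ne0$. Suppose that $W$ has a non-zero finite factor $Q$, and let $I$ be the annihilator of $Q$. By 7.1, $I=a_1R+\dots+a_kR$ for some $a_1,\dots,a_k$.

The finite ring $R/I$ has only finitely many simple modules. Hence, for all but finitely many $n$,
$$S_n=IS_n=a_1S_n+\dots+a_kS_n.$$
It follows that $W=a_1W+\dots+a_kW$, and so $Q=0$, a contradiction. Thus $W$ is not residually finite. ∎

**7.3** Fix a finite algebra $K\in\mathcal V$. Let $R_K$ be the free ring on the following symbols:

- $\epsilon_\tau$, for $\tau\in K$;
- $r_{f,i,\bar\tau}$, for $f$ an $n$-ary basic operation, $1\le i\le n$ and $\bar\tau\in K^n$.

This ring is finitely generated.

Let $A\in\mathcal V$, and let $\pi:A\to K$ be a surjective homomorphism with abelian kernel $\alpha$. Choose a zero $o_\tau$ in each class $A_\tau=\pi^{-1}(\tau)$. By (A2), the $A_\tau$ are abelian groups, and
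$$f(x_1,\dots,x_n)=f(o_{\tau_1},\dots,o_{\tau_n})+\sum_i r_{f,i,\bar\tau}(x_i)\qquad(x_i\in A_{\tau_i})\tag{2}$$
for unique homomorphisms $r_{f,i,\bar\tau}:A_{\tau_i}\to A_{f(\bar\tau)}$. Extend these homomorphisms by zero to
$$\mathsf M(A)=\bigoplus_{\tau\in K}A_\tau,$$
and let $\epsilon_\tau$ act as the projection onto $A_\tau$. Then $\mathsf M(A)$ is an $R_K$-module.

A submodule $Z$ is the sum of its components $Z\cap A_\tau$. By (2), the cosets of these components form a congruence $\delta_Z\subseteq\alpha$.

Conversely, a congruence $\delta\subseteq\alpha$ is compatible with $d$. On each $A_\tau$, it is therefore the coset partition of the subgroup $o_\tau/\delta$. The maps $r_{f,i,\bar\tau}$ are restrictions of polynomials and preserve zero, so these subgroups form a submodule.

Hence $Z\mapsto\delta_Z$ is an isomorphism from the lattice of submodules onto the lattice of congruences below $\alpha$.

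**7.4 Lemma.** *Every factor module of $\mathsf M(A)$ is residually finite.*

*Proof.* Let $Z$ be a submodule and let $x\notin Z$. Some component $x_\tau$ of $x$ is not in $Z$. As $A/\delta_Z\in\mathcal V$, a congruence $\theta\supseteq\delta_Z$ of finite index separates $x_\tau$ and $o_\tau$. Write $\theta\cap\alpha=\delta_{Z'}$. Then $Z'\supseteq Z$ has finite index and $x\notin Z'$. ∎

**7.5 Proposition.** *Let $K\in\mathcal V$ be finite. There is a bound on the orders of the subdirectly irreducible algebras in $\mathcal V$ which have a non-zero abelian congruence with factor isomorphic to $K$.*

*Proof.* Suppose that $A_1,A_2,\dots$ are such algebras of unbounded orders, with projections $\pi_n:A_n\to K$. By 7.3, the modules $\mathsf M(A_n)$ are finite and cocyclic. Their orders are unbounded, since $|\mathsf M(A_n)|\ge|A_n|/|K|$.

Form the fibre product
$$P=\Big\{(x_n)\in\prod A_n\;\Big|\;\pi_1(x_1)=\pi_2(x_2)=\cdots\Big\}\in\mathcal V.$$
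It maps onto $K$. The kernel is abelian, because the condition of 1.3 can be checked in each coordinate. With the zeros chosen coordinatewise, $\mathsf M(P)\simeq\prod\mathsf M(A_n)$. Now 7.2 contradicts 7.4. ∎

## 8. The synthesis

**8.1 Theorem.** *A residually finite variety of finite signature with a weak difference term has a finite residual bound.*

*Proof.* Let $m$ be as in 5.3, and let $A$ be a subdirectly irreducible member of the variety, with monolith $\mu$.

If $\mu$ is not abelian, then $(0:\mu)=0$, and so $|A|\le m$.

If $\mu$ is abelian, then $(0:\mu)$ is a non-zero abelian congruence by 6.2, and its index is at most $m$. The signature is finite, so there are only finitely many algebras $K$ of order at most $m$, up to isomorphism. Apply 7.5 to each of those lying in the variety. ∎

**8.2 Corollary.** (Pixley's problem) *A congruence modular variety of finite signature which contains arbitrarily large finite subdirectly irreducible algebras contains an infinite one.*

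*Proof.* Combine 8.1 and 1.4. ∎

**8.3 Corollary.** (The restricted Quackenbush problem for Taylor algebras) *Let $A$ be a finite algebra of finite signature generating a Taylor variety. If this variety contains arbitrarily large finite subdirectly irreducible algebras, then it contains an infinite one.*

*Proof.* The variety is locally finite, so it has a weak difference term by 1.4. Apply 8.1. ∎

**8.4 Corollary.** *Every residually finite congruence modular variety of finite signature is generated by a finite algebra and is finitely based. In particular, this holds for residually finite varieties of quasigroups and of loops.*

*Proof.* By 8.1, there are only finitely many subdirectly irreducible members up to isomorphism, and their product generates the variety. By [13], a congruence modular variety of finite signature with a finite residual bound is finitely based. ∎

**8.5 Remark.** The finite basis theorem of [13] was extended in [8] to varieties with a difference term. A difference term is a weak difference term, so 8.4 holds for these varieties too.

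**8.6 Remark.** The proof uses compactness and gives no explicit residual bound. It does not decide the restricted Quackenbush problem for finite algebras that are not Taylor. For semigroups, that problem was settled earlier by other methods ([10], [12]).

## References

[1] K. A. Baker, *Finite equational bases for finite algebras in a congruence-distributive equational class*, Adv. Math. 24 (1977), 207–243.

[2] R. Freese, R. McKenzie, *Residually small varieties with modular congruence lattices*, Trans. Amer. Math. Soc. 264 (1981), 419–430.

[3] R. Freese, R. McKenzie, *Commutator Theory for Congruence Modular Varieties*, London Math. Soc. Lecture Note Ser. 125, 1987.

[4] D. Herbera, T. Kepka, P. Němec, *Hamiltonian selfdistributive quasigroups*, arXiv preprint, March 2004.

[5] D. Hobby, R. McKenzie, *The Structure of Finite Algebras*, Contemp. Math. 76, 1988.

[6] K. Kaarli, A. F. Pixley, *Affine complete varieties*, Algebra Universalis 24 (1987), 74–90.

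[7] K. A. Kearnes, E. W. Kiss, *The Shape of Congruence Lattices*, Mem. Amer. Math. Soc. 222 (2013), no. 1046.

[8] K. A. Kearnes, Á. Szendrei, R. Willard, *A finite basis theorem for difference-term varieties with a finite residual bound*, Trans. Amer. Math. Soc. 368 (2016), 2115–2143.

[9] K. A. Kearnes, R. Willard, *Residually finite, congruence meet-semidistributive varieties of finite type have a finite residual bound*, Proc. Amer. Math. Soc. 127 (1999), 2841–2850.

[10] E. A. Golubov, M. V. Sapir, *Varieties of finitely approximable semigroups*, Dokl. Akad. Nauk SSSR 247 (1979).

[11] J. Lewin, *Subrings of finite index in finitely generated rings*, J. Algebra 5 (1967), 84–88.

[12] R. McKenzie, *Residually small varieties of semigroups*, Algebra Universalis 13 (1981), 171–201.

[13] R. McKenzie, *Finite equational bases for congruence modular varieties*, Algebra Universalis 24 (1987), 224–250.

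[14] R. McKenzie, *The residual bounds of finite algebras*, Internat. J. Algebra Comput. 6 (1996), 1–28.

[15] A. Yu. Ol'shanskii, *Varieties of finitely approximable groups*, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969), 915–927.

[16] R. W. Quackenbush, *Equational classes generated by finite algebras*, Algebra Universalis 1 (1971), 265–266.

[17] R. Willard, *A finite basis theorem for residually finite, congruence meet-semidistributive varieties*, J. Symbolic Logic 65 (2000), 187–200.

[18] R. Willard, *Four unsolved problems in congruence permutable varieties*, talk at the Conference on Order, Algebra, and Logics, Nashville, 2007.
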